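# The Guderley converging shock is nonlinearly unstable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Guderley's self-similar converging shock is linearly and nonlinearly unstable under non-radial perturbations, modulo all symmetries of the Euler equations. This holds in dimensions two and three, for every adiabatic exponent $1<\gamma\le 5/3$. Compactly supported perturbations, arbitrarily small in every $C^j$ norm, produce a pressure asymmetry of fixed size along the front before it collapses. We also show that the number of unstable angular modes tends to infinity as $\gamma\downarrow1$. The proofs use no numerical input.

## 1. Introduction

Consider the Euler equations for an ideal gas in $\mathbb R^d$, $d\in\{2,3\}$:
$$
\rho_t+\operatorname{div}(\rho u)=0,\qquad (\rho u)_t+\operatorname{div}(\rho u\otimes u)+\nabla p=0,
$$
$$
\Big(\tfrac{p}{\gamma-1}+\tfrac12\rho|u|^2\Big)_t+\operatorname{div}\Big[\Big(\tfrac{\gamma p}{\gamma-1}+\tfrac12\rho|u|^2\Big)u\Big]=0 .
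$$
Guderley's solution [9] is a radial self-similar flow for $t<0$. A shock at $|x|=|t|^{1/\lambda}$, with $\lambda>1$, runs into the state $(\rho,u,p)=(1,0,0)$. Velocity and pressure blow up when it reaches the origin. The basic question is whether this focusing survives small imperfections.

### Previous results

Jenssen and Tsikkou [12] showed, assuming numerically observed properties of the profile, that the solution and its reflection form an unbounded weak solution. Jang, Liu and Schrecker constructed the converging profile for $1<\gamma\le3$, proved uniqueness of $\lambda$ for $\gamma\le5/3$ [10], and constructed the reflected shock [11]. Cialdea, Shkoller and Vicol [3] showed that the solution can arise from shock-free data.

The strongest stability result is Cialdea's computer-assisted theorem [2]. For $d=3$ and $1<\gamma\le5/3$, the solution is nonlinearly stable under *radial* perturbations, including a small counter-pressure. The instability theorem of Cicortas, Rodnianski and Sandine [4] concerns different solutions, namely shock-free isentropic implosions.

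Without symmetry, instability of Guderley's solution has long been expected. The evidence comes from approximate shock dynamics [6, 17] and from numerical eigenvalue computations [1, 14, 18]. The introduction of [2] describes the expected picture as stability within radial symmetry and instability outside it, and that paper proves the first half. To our knowledge the second half has not been proved, even for the linearized equations. We prove it here.

### Results

Write $\omega=x/|x|$. For a flow with one closed shock front, let $p_+$ be the pressure just behind the front. Define the *asymmetry*
$$
\mathcal A(t)=\log\frac{\max p_+(t,\cdot)}{\min p_+(t,\cdot)} .
$$
It vanishes for radial flows. Translations, rotations, Galilean boosts and scalings change it only by reparametrizing time. Growth of $\mathcal A$ therefore cannot be removed by adjusting the centre, the collapse time or the scale.

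**Theorem A (linear instability).** *Let $d\in\{2,3\}$ and $1<\gamma\le5/3$. There is $\sigma>0$ with the following property. For every spherical harmonic $Y$ of degree one, the Euler equations and jump conditions, linearized at Guderley's solution, have a solution such that:*

- *it vanishes ahead of the shock;*
- *it is real-analytic behind the shock, including across the sonic surface;*
- *the perturbation of $\log p_+$ is $2|t|^{-\sigma/\lambda}Y(\omega)$.*

*This solution is a normal mode if $\sigma\ne1$ and a generalized mode if $\sigma=1$.*

**Theorem B (nonlinear instability).** *Let $d,\gamma,\sigma$ be as in Theorem A. There are constants $\delta,R_0,K_j>0$ such that the following holds for all small $\varepsilon>0$. Define $t_\varepsilon\in(-1,0)$ by $\varepsilon|t_\varepsilon|^{-\sigma/\lambda}=\delta$. There is a solution of the Euler equations on $[-1,t_\varepsilon]\times\mathbb R^d$, smooth up to a single smooth Lax shock from both sides, such that:*

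1. *The state ahead of the shock is $(1,0,0)$. The solution equals Guderley's for $|x|\ge R_0$.*
2. *At $t=-1$, the front and the state behind it differ from Guderley's by at most $K_j\,\varepsilon|\log\varepsilon|$ in $C^j$, for every $j$.*
3. *For $-1\le t\le t_\varepsilon$,*
$$\varepsilon|t|^{-\sigma/\lambda}\le\mathcal A(t)\le3\varepsilon|t|^{-\sigma/\lambda}.$$

*In particular $\mathcal A(t_\varepsilon)\ge\delta$, however small $\varepsilon$ is.*

In item 2, Guderley's exterior state is continued analytically slightly across its own shock.

**Theorem C (many unstable modes).** *Fix $d\in\{2,3\}$, $\ell\ge1$ and $0<\delta'<1/2$. If $\gamma-1$ is small enough, the linearized problem has normal modes of angular degree $\ell$ growing like $|t|^{-\sigma/\lambda}$, one with $\sigma\in(0,\delta')$ and one with $|\sigma-1|<\delta'$. Theorem B also holds with the first of these exponents, with a front whose leading deformation is a harmonic of degree $\ell$.*

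We do not determine $\sigma$ in Theorem A or describe the flow after $t_\varepsilon$. We treat degrees $\ell\ge2$ only for $\gamma$ near $1$.

### Method

We define an Evans function $E(s,L)$ whose zeros are the growth rates in degree $\ell$, where $L=\ell(\ell+d-2)$. It is positive for large real $s$. The key step is a comparison argument showing that, when $L>0$, it is also positive for small $s>0$. In degree one, translations give a zero at $s=1$, so there must be a second zero.

Parity arguments of this kind are standard for travelling waves [7, 16]. The choice of degree one is suggested by Whitham's approximation [17], which predicts the two rates $1$ and $\lambda-1$ there.

For Theorem B we expand in powers of the growing mode, as in the classical construction of unstable manifolds and in Grenier's method [8]. The $n$-th term has growth rate $n\sigma$ and angular degree $O(n)$. In this range of frequencies the shock problem satisfies an estimate without loss of derivatives. Nagumo's weighted norms [15] then show that the series converges to an exact solution.

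Throughout, $K$ denotes a constant that may change from line to line.

## 2. The profile

Set
$$
m=d-1,\qquad \mu=\lambda-1,\qquad k=\frac{2\mu}\gamma,\qquad \beta=\frac2{\gamma+1},
$$
$$
\tau=-\frac{\log|t|}{\lambda},\qquad \xi=\log|x|+\tau,\qquad Q=\frac{|x|}{\lambda|t|}.
$$
Guderley's shock is at $\xi=0$. Behind it,
$$u=QV(\xi)\omega,\qquad p=Q^2P(\xi),\qquad \rho=R(\xi).$$
Put
$$
W=1+V,\qquad C^2=\gamma P/R,\qquad \Delta=C^2-W^2,\qquad q=(2+P'/P)/\gamma .
$$
The functions $V,C$ are those of [10, 12]. The Euler equations become
$$
V'+Wq+dV+k=0,\qquad WV'+C^2q+V(\lambda+V)=0,\qquad R'/R=q+k/W. \tag{2.1}
$$
The jump conditions give
$$V(0)=-\beta,\qquad W(0)=1/R(0)=(\gamma-1)\beta/2,\qquad C(0)^2=\gamma\beta W(0).$$
From (2.1),
$$
-(\log C^2)'=\Theta:=2+\frac kW-(\gamma-1)q,\qquad \Delta q=g(V):=mV^2+(m-\mu+k)V+k. \tag{2.2}
$$

We use the following result, which is the main theorem of [10, §2.2] together with the remark after it.

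**Existence theorem (Jang–Liu–Schrecker).** *For $1<\gamma\le5/3$ there is a unique $\lambda$ admitting a profile with these properties. It is analytic on $[0,\infty)$, $V$ increases to $0$, and $C$ decreases to $0$. The function $\Delta$ has a single zero $\xi_*$, the sonic point. The value $V_*=V(\xi_*)$ is the smaller root of $g$, possibly double, and*
$$
2\lambda+(2+d(\gamma-1))V_*>0. \tag{2.3}
$$

In the notation of [10], the profile passes through $P_6$ with $z\in(z_g,z_M]$. Inequality (2.3) says that $V_6>V_4$. It holds because these two values agree at $z_g$, while $V_6$ increases and $V_4$ decreases with $z$.

A subscript $*$ denotes evaluation at $\xi_*$, and $g_V=dg/dV$.

**Lemma 1.** *We have $m=\mu/W_*+k/|V_*|>\mu+k$. On $[0,\xi_*]$:*

(a) $W\le\frac12$, $\ q\ge0$ and $g_V+2Wq\le0$;

(b) $0<|V|+\frac12(m-\mu-k)\le V'\le d$;

(c) $\Phi:=C^2\Theta-(\gamma-1)WV'>0$.

*Proof.* The first identity is $g(V_*)=0$, since $g=mVW-\mu V+kW$.

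(a) As $k\ge\mu$, we have $V_*\le-(m-\mu+k)/(2m)\le-\frac12$. For $\xi<\xi_*$, convexity of $g$ and monotonicity of $C$ give
$$0\le g\le-g_V\,(V_*-V),\qquad \Delta\ge W_*^2-W^2\ge2W(V_*-V).$$
Now use $q=g/\Delta$ and continuity at $\xi_*$.

(b) Insert $0\le Wq\le-g_V/2$ into the first equation of (2.1).

(c) By (2.1), $\Phi=C^2(2+k/W)+(\gamma-1)V(\lambda+V)$. Differentiating gives
$$
\Phi'+(2+k/W)\Phi=V'\big[(\gamma-1)(\mu-1-k)-kC^2/W^2\big]<0 .
$$
At $\xi_*$ we have $C=W$ and $V(\lambda+V)=W(dV+k)$. Hence $\Phi_*$ is $W_*$ times the left side of (2.3), which is positive. Integrating backwards proves (c). ∎

In particular $a:=(W-C)'(\xi_*)>0$.

## 3. The perturbation equations and the Evans function

From now on $\nabla$ and $\operatorname{div}$ act on the unit sphere. Write a general flow behind the shock as
$$
u=Q\big((V+v)\omega+b\big),\qquad p=Q^2Pe^{\gamma\pi},\qquad \rho=Re^{\pi-\kappa},
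$$
where $b$ is tangent to the sphere. Let $U=(\pi,v,b,\kappa)$ and $\theta=(\gamma-1)\pi+\kappa$. Let
$$\mathcal D=\partial_\tau+(W+v)\partial_\xi+b\cdot\nabla,$$
acting covariantly on $b$. The Euler equations are exactly
$$
\begin{aligned}
&\mathcal D\pi+v_\xi+\operatorname{div}b+(q+d)v=0,\\
&\mathcal Dv+C^2e^\theta\pi_\xi+(\lambda+2V+V')v+C^2q(e^\theta-1)+v^2-|b|^2=0,\\
&\mathcal Db+C^2e^\theta\nabla\pi+(\lambda+2V+2v)b=0,\\
&\mathcal D\kappa-kv/W=0 .
\end{aligned}\tag{3.1}
$$

A front $\xi=\eta(\tau,\omega)$ has outward normal $\mathbf n$ and inward normal speed $QD$, where
$$
\mathbf n=\frac{\omega-\nabla\eta}{\sqrt{1+|\nabla\eta|^2}},\qquad D=\frac{1-\eta_\tau}{\sqrt{1+|\nabla\eta|^2}} .
$$
With the state $(1,0,0)$ ahead, the Rankine–Hugoniot conditions at $\xi=\eta$ are
$$
(V+v)\omega+b=-\beta D\mathbf n,\qquad Pe^{\gamma\pi}=\beta D^2,\qquad Re^{\pi-\kappa}=\frac{\gamma+1}{\gamma-1}. \tag{3.2}
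$$
This is a Lax shock whenever $D>0$. Moreover,
$$
\log p_+=2\eta+2\log D+\text{a function of }t . \tag{3.3}
$$

### Normal modes

Let $Y$ be a spherical harmonic of degree $\ell$, and let $L=\ell(\ell+d-2)$. In the linearization of (3.1)–(3.2), take $\pi,v,\kappa,\eta$ proportional to $e^{s\tau}Y$, and $b=e^{s\tau}\psi\nabla Y$. The amplitudes $F=(\pi,v,\psi,\kappa)(\xi)$ satisfy
$$
\begin{aligned}
&(s+W\partial_\xi)\pi+v'+(q+d)v-L\psi=0,\\
&(s+W\partial_\xi)v+C^2\pi'+(\lambda+2V+V')v+C^2q\theta=0,\\
&(s+W\partial_\xi)\psi+(\lambda+2V)\psi+C^2\pi=0,\\
&(s+W\partial_\xi)\kappa-kv/W=0 .
\end{aligned}\tag{3.4}
$$
We abbreviate this as $\mathcal L_{s,L}F=0$. The boundary condition is $F(0)=\eta J(s)$, where
$$
J(s)=\Big(\tfrac2\gamma(1-s)-q,\ \ \beta s-V',\ \ \beta,\ \ \tfrac2\gamma(1-s)+\tfrac kW\Big)\Big|_{\xi=0}. \tag{3.5}
$$
Let $F_s$ be the solution of (3.4) on $[0,\xi_*)$ with $F_s(0)=J(s)$.

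### The sonic point

Put $z=v-C\pi$ and $z_+=v+C\pi$. The first two equations of (3.4) give
$$
(C-W)z'=sz+\alpha v+C^2q\theta+CL\psi+\tfrac12(C-W)\Theta C\pi, \tag{3.6}
$$
where $\alpha=\lambda+2V+V'-C(q+d)$. The corresponding equation for $z_+$ has leading coefficient $C+W$. With $X=(z_+,\psi,\kappa)$, the system therefore has the form
$$
(\xi_*-\xi)z'=a_1z+a_2\cdot X,\qquad X'=a_3z+a_4X . \tag{3.7}
$$
The coefficients are affine in $s$ and holomorphic near $[0,\xi_*]$. Define
$$\nu(s):=a_1(\xi_*)=\nu_0+s/a .$$

To find $\nu_0$, set $s=0$ and $S=L\psi$. Solving (3.4) for the derivatives gives
$$
\Delta\pi'=-WS+(g_V+2Wq)v-C^2q\theta,\qquad v'=S-(q+d)v-W\pi',\qquad \kappa'=\frac{kv}{W^2}. \tag{3.8}
$$
This yields a closed system for $(v,\theta)$ with source $S$. Its coefficient matrix has trace
$$
\mathcal T=-q-d-\frac{W(g_V+2Wq)+(\gamma-1)C^2q}{\Delta}.
$$
The equations for $\psi$ and $\kappa$ are regular, and a holomorphic change of unknowns preserves the residue of the trace. Hence $\mathcal T=\nu_0/(\xi_*-\xi)+O(1)$. At $\xi_*$ we have $q\Delta'=g_VV'$ and $\Delta'=-\Phi-(\gamma+1)WV'$. It follows that
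$$
\nu_0=-\frac{Wg_V\Phi}{(\Delta')^2}\Big|_{\xi_*}\ge0 .
$$
In particular $\operatorname{Re}\nu(s)>0$ whenever $\operatorname{Re}s>0$.

**Lemma 2.** *Let $\operatorname{Re}\nu(s)>0$.*

(a) *Given $G$ holomorphic at $\xi_*$ and a value $X(\xi_*)$, the equation $\mathcal L_{s,L}F=G$ has a unique solution holomorphic at $\xi_*$. It depends holomorphically on $s$.*

(b) *For the solution $F_s$, the limit*
$$E(s,L)=\lim_{\xi\uparrow\xi_*}(\xi_*-\xi)^{\nu(s)}z(\xi)$$
*exists, and $(\xi_*-\xi)^{\nu(s)}X\to0$. The function $E$ is holomorphic in $s$ and real for real $s$.*

(c) *$F_s$ is holomorphic at $\xi_*$ if and only if $E(s,L)=0$. At a multiple zero of $E$, the derivative $\partial_sF_s$ is also holomorphic at $\xi_*$.*

*Proof.* Since $j+\nu\ne0$ for all integers $j\ge0$, the Taylor coefficients in (a) are determined recursively. The singularity is of the first kind, so the series converges, locally uniformly in $s$ [5, Ch. 4].

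By (a), the holomorphic solutions of the homogeneous system fill out a graph $z=\Gamma(\xi,s)\cdot X$ near $\xi_*$, with $\Gamma$ holomorphic. For any solution of (3.7), the function $\zeta=z-\Gamma\cdot X$ satisfies
$$\zeta'=\Big(\frac{a_1}{\xi_*-\xi}-\Gamma\cdot a_3\Big)\zeta .$$
Thus $\zeta$ is a constant $E$ times $(\xi_*-\xi)^{-\nu}$ times a nonvanishing holomorphic factor equal to $1$ at $\xi_*$. Also $|X|\le K(1+\int^\xi|\zeta|)$. This proves (b) and the first claim in (c).

Finally, let $H_s$ be the holomorphic solution with the same $X$-component as $F_s$ at a fixed point just below $\xi_*$. Then $F_s-H_s=O(E(s,L))$ locally uniformly on $[0,\xi_*)$. So $\partial_sF_s=\partial_sH_s$ at a multiple zero. ∎

## 4. Proof of Theorem A

**Lemma 3.** *For each $L\ge0$, we have $E(s,L)>0$ for all large real $s$.*

*Proof.* For a small constant $c>0$, let
$$\mathcal E=W(v^2+C^2\pi^2+\psi^2+c\kappa^2)+2C^2\pi v .$$
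Multiply the equations (3.4) by $C^2\pi$, $v$, $\psi$, $c\kappa$ and add. For large $s$ this gives
$$\mathcal E'\le-(2s-K)(v^2+C^2\pi^2+\psi^2+c\kappa^2)\le0 .$$
By (3.5),
$$\mathcal E(0)=-s^2W(0)\big[\beta^2(1+2/\gamma)-4c/\gamma^2\big]+O(s)<0 .$$
Since $2\mathcal E\ge-(C-W)z^2$, we obtain $(C-W)z^2\ge2|\mathcal E(0)|$ on $[0,\xi_*)$. Also $z(0)=s(\beta+2C(0)/\gamma)+O(1)>0$. Hence $z\to+\infty$ at $\xi_*$, and Lemma 2 gives $E>0$. ∎

**Proposition 4.** *For each $L>0$, we have $E(s,L)>0$ for all small $s>0$.*

*Proof.* **Step 1: comparison with the scaling mode.** Take $s=0$. The profile equations are invariant under shifts of $\xi$. Therefore
$$(\pi_0,v_0,\kappa_0)=(2/\gamma-q,\ -V',\ 2/\gamma+k/W),\qquad\theta_0=\Theta,$$
solves (3.8) with $S=0$. By (3.5) it has the same initial values as the corresponding components of $F_0$. The differences $\tilde\pi=\pi-\pi_0$, $\tilde v=v-v_0$, $\tilde\kappa=\kappa-\kappa_0$, $\tilde\theta=\theta-\theta_0$ thus solve (3.8) with $S=L\psi$ and zero initial data.

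Recall that $\psi(0)=\beta>0$. We work on the maximal interval $[0,\xi_1)\subset[0,\xi_*)$ on which $\psi>0$, and use Lemma 1 throughout.

First, the Wronskian $Z=\Theta\tilde v+V'\tilde\theta$ satisfies
$$
Z'=\mathcal TZ+\Phi S/\Delta,\qquad Z(0)=0. \tag{4.1}
$$
So $Z>0$ on $(0,\xi_1)$.

Second, substitute $\tilde\theta=(Z-\Theta\tilde v)/V'$ into (3.8). This gives
$$\tilde v'=c(\xi)\tilde v+\frac{C^2}{\Delta}\Big(S+\frac{WqZ}{V'}\Big)$$
for some function $c$ continuous on $[0,\xi_*)$. So $\tilde v\ge0$, and then $\tilde\kappa\ge0$.

Third,
$$\Delta\tilde\pi'+(\gamma-1)C^2q\tilde\pi=-WS+(g_V+2Wq)\tilde v-C^2q\tilde\kappa\le0 .$$
So $\tilde\pi\le0$.

Finally, let $\mathcal K=W\partial_\xi+\lambda+2V$. Since $2C^2/\gamma\le2\beta(1-\beta)\le\frac12$,
$$\mathcal K\psi=-C^2\pi\ge-C^2\pi_0\ge C^2q-\tfrac12 .$$
On the other hand, (2.1) and $V'+\lambda+2V\ge W$ give
$$\mathcal K(1-2W)=C^2q-V^2-W(V'+\lambda+2V)\le C^2q-V^2-W^2\le C^2q-\tfrac12 .$$
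The function $\psi-(1-2W)$ equals $1-\beta>0$ at $\xi=0$, and $\mathcal K$ is regular on $[0,\xi_*]$. So this function stays above a positive constant. Since $1-2W\ge0$, we conclude that $\xi_1=\xi_*$ and $\inf\psi>0$.

**Step 2: the case $\nu_0>0$.** By (4.1), $\liminf_{\xi\uparrow\xi_*}(\xi_*-\xi)^{\nu_0}Z>0$. In the variables $(z,X)$,
$$
Z=\chi z+O(1+|X|),\qquad \chi=\tfrac12\big(\Theta-(\gamma-1)V'/C\big),\qquad \chi_*=\frac{\Phi_*}{2C_*^2}>0 . \tag{4.2}
$$
Lemma 2 applies at $s=0$ and gives $E(0,L)>0$. The claim follows by continuity.

**Step 3: the case $\nu_0=0$.** Now $\mathcal T$ is bounded, so (4.1) gives $Z\to+\infty$ at $\xi_*$. For a small constant $c>0$ and all small $s\ge0$, (3.7) gives
$$(c|z|+|X|)'\le\Big(\frac1{2(\xi_*-\xi)}+K\Big)(c|z|+|X|).$$
Hence $|z|+|X'|\le K(\xi_*-\xi)^{-1/2}$ uniformly in $s$. We may therefore write
$$(\xi_*-\xi)z'=\nu(s)z+f(s,\xi),$$
where $f$ is jointly continuous up to $\xi=\xi_*$ and $|f(s,\xi)-f(s,\xi_*)|\le K(\xi_*-\xi)^{1/2}$.

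At $s=0$ this gives $z=-f(0,\xi_*)\log(\xi_*-\xi)+O(1)$. Since $Z\to+\infty$, (4.2) forces $f(0,\xi_*)>0$. So there is $\xi_2<\xi_*$ such that, for all small $s>0$, we have $z(\xi_2)>0$ and $f>0$ on $[\xi_2,\xi_*]$. Then $(\xi_*-\xi)^{\nu(s)}z$ is positive and increasing on $[\xi_2,\xi_*)$, and $E(s,L)>0$. ∎

*Proof of Theorem A.* Take $\ell=1$, so that $L=m$. Spatial translation of Guderley's solution gives the explicit solution
$$F_1=e^{-\xi}\,(-q,\ -V-V',\ -V,\ k/W),$$
as can be checked from (2.1). It is analytic, so $E(1,m)=0$.

By Lemma 3 and Proposition 4, $E(\cdot,m)$ is positive near both ends of $(0,\infty)$. Hence either it has a zero $\sigma>0$ with $\sigma\ne1$, or $\sigma=1$ is a multiple zero. In these two cases take, respectively, the amplitudes
$$
(F,\eta)=\frac{e^{\sigma\tau}}{1-\sigma}(F_\sigma,1),\qquad (F,\eta)=-\partial_s\big[e^{s\tau}(F_s,1)\big]_{s=1}. \tag{4.3}
$$
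By Lemma 2 they are analytic at $\xi_*$, and hence on $[0,\infty)$. The resulting linearized solution $(U^{\rm lin},\eta^{\rm lin})$ satisfies
$$
\eta^{\rm lin}-\partial_\tau\eta^{\rm lin}=e^{\sigma\tau}Y . \tag{4.4}
$$
By (3.3), the perturbation of $\log p_+$ is twice this quantity. ∎

## 5. The inhomogeneous problem

Fix a thin convex complex neighbourhood $\mathcal O$ of $[0,\xi_*]$. We require the profile to be holomorphic near $\overline{\mathcal O}$, and $\xi_*$ to be the only singular point of (3.4) there. Consider
$$
\mathcal L_{s,L}F=G,\qquad F(0)=\eta J(s)+f, \tag{5.1}
$$
with $F,G$ holomorphic in $\mathcal O$ and $f\in\mathbb C^4$.

By Lemma 2(a), this reduces to four linear equations for $X(\xi_*)$ and $\eta$. They are singular exactly when $E(s,L)=0$. By Lemma 3, the solution operator $\mathcal R(s):(G,f)\mapsto(F,\eta)$ is meromorphic in $\operatorname{Re}s>0$.

Consequently, for $s_1>0$, the time-dependent problem with data $\tau^ie^{s_1\tau}(G,f)$ has the solution
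$$
\operatorname*{Res}_{s=s_1}\ \frac{i!\,e^{s\tau}}{(s-s_1)^{i+1}}\,\mathcal R(s)(G,f). \tag{5.2}
$$
This is $e^{s_1\tau}$ times a polynomial in $\tau$. The polynomial has degree at most $i$ if $E(s_1,L)\ne0$.

For small $\epsilon_0>0$ and $0\le r<1$, define the closed convex sectors
$$
\Omega_r=\big\{\xi:\ |\xi|\le\xi_*e^{\epsilon_0(1+r)},\ |\arg\xi|\le\epsilon_0(1+r)\big\}\subset\mathcal O .
$$
Let $\|\cdot\|_r$ be the supremum norm on $\Omega_r$. In the next lemma, the third components of $F,G,f$ are multiplied by $\sqrt L$ before norms are taken.

**Lemma 5.** *Given $H$, there are $\epsilon_0,s_0,K>0$ such that every solution of (5.1) with real $s\ge s_0$ and $\sqrt L\le Hs$ satisfies*
$$
\|F\|_r+s|\eta|\le K\big(s^{-1}\|G\|_r+|f|\big),\qquad 0\le r<1 .
$$
*In particular $E(s,L)\neq0$ in this range.*

*Proof.* Put
$$B=\sqrt L\,\psi,\qquad h=\sqrt L/s,\qquad \Sigma=\sqrt{1+h^2\Delta},\qquad \Lambda=W+C\Sigma .$$
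For small $\epsilon_0$, the functions $\Sigma$ and $\Lambda$ are holomorphic and bounded away from zero on the sectors, uniformly in $h\in[0,H]$. Use the unknowns $(w,I,B,\kappa)$, where
$$w=v-C\Sigma\pi+hWB,\qquad I=v+W\pi,\qquad\text{so that}\qquad \pi=(I+hWB-w)/\Lambda .$$
Up to errors $O(|F|+|G|)$, the equations are
$$
\Delta w'=s\Lambda w,\qquad I'=\frac s\Lambda(-I+hC\Sigma B+w),
$$
$$
B'=-\frac sW\Big(B+\frac{hC^2}\Lambda(I+hWB-w)\Big),\qquad \kappa'=-\frac sW\kappa .
$$
Let $M=s^{-1}(\|F\|_r+\|G\|_r)$.

*The component $w$.* The function $\Lambda(\xi_*-\xi)/\Delta$ is holomorphic, and positive on $[0,\xi_*]$. Its real part is therefore at least some $c>0$ on the sectors. Along a segment $\xi_*+\varsigma(\xi-\xi_*)$, $0<\varsigma\le1$, we get
$$\varsigma\,\frac{d|w|}{d\varsigma}\le-cs|w|+KsM .$$
Since $w$ is bounded at $\varsigma=0$, it follows that $\|w\|_r\le KM$.

*The front.* In the variables $(\pi,v,B,\kappa)$ we have $J(s)=s(-2/\gamma,\beta,h\beta,-2/\gamma)+O(1)$. The $w$-component of this vector is
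$$s\big(\beta+2C\Sigma/\gamma+h^2W\beta\big)+O(1)\ge s\beta/2 .$$
Hence $s|\eta|+|F(0)|\le K(M+|f|)$.

*The other components.* The vector $\hat X=(\sqrt{C/W}\,I,\sqrt\Sigma\,B,\kappa)$ satisfies $\hat X'=s\mathsf M\hat X+O(sM)$. On $[0,\xi_*]$, the matrix $\mathsf M$ is a negative definite diagonal matrix plus a real antisymmetric one. If $\epsilon_0$ is small, then along each ray from $0$ in $\Omega_r$,
$$\frac{d|\hat X|}{d|\xi|}\le-cs|\hat X|+KsM .$$
So $\|\hat X\|_r\le|\hat X(0)|+KM$.

Altogether $\|F\|_r+s|\eta|\le K(M+|f|)$. For large $s$, the term $Ks^{-1}\|F\|_r$ is absorbed on the left. ∎

## 6. Proof of Theorem B

The proof applies to any linearized solution of the form (4.3), of any angular degree $\ell\ge1$. Take $Y$ to be a function of $\omega_d$ alone, normalized by $\max Y-\min Y=1$.

### Step 1: a formal solution

Use the coordinate $y=\xi-\eta(\tau,\omega)$, and regard $U$ as a function of $(\tau,y,\omega)$. In (3.1) this replaces $\partial_\tau$ by $\partial_\tau-\eta_\tau\partial_y$ and $\nabla$ by $\nabla-\nabla\eta\,\partial_y$. The profile is evaluated at $y+\eta$. Equations (3.1)–(3.2) become
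$$
\mathcal LU=\mathcal N(y,\omega,\Xi),\qquad U|_{y=0}-\mathcal J\eta=\mathcal M(\hat\eta), \tag{6.1}
$$
where
$$\hat\eta=(\eta,\eta_\tau,\nabla\eta),\qquad\Xi=(U,U_\tau,U_y,\nabla U,\hat\eta).$$
Here $\mathcal L$ and $\mathcal J$ are the linear operators whose modes are (3.4) and (3.5). In Cartesian components, $\mathcal N$ and $\mathcal M$ are power series in $\Xi$ that begin with quadratic terms and converge uniformly for small $\Xi$. Their coefficients are holomorphic in $y\in\mathcal O$ and polynomial in $\omega$ of bounded degree.

Say that a scalar function has *angular degree* at most $N$ if it is a polynomial of degree at most $N$ in $\omega_d$. Say the same of a tangent field that is the gradient of such a function. These objects are combinations of zonal harmonics of degree at most $N$, or of their gradients. We have $|\nabla\omega_d|^2=1-\omega_d^2$ and $\nabla^2\omega_d=-\omega_d\,\mathrm{Id}$. Hence angular degrees are subadditive under the products
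$$f_1f_2,\qquad f_1\nabla f_2,\qquad\nabla f_1\cdot\nabla f_2,\qquad\nabla_{\nabla f_1}\nabla f_2,$$
and are not increased by $\nabla$ or $\operatorname{div}$. These are the only angular operations in (6.1).

We seek
$$
(U,\eta)=\sum_{n\ge1}e^{n\sigma\tau}(U_n,\eta_n), \tag{6.2}
$$
with first term $(U^{\rm lin},\eta^{\rm lin})$. Each $(U_n,\eta_n)$ is to be polynomial in $\tau$, holomorphic in $y\in\mathcal O$, and of angular degree at most $n\ell$. A subscript $n$ denotes the coefficient of $e^{n\sigma\tau}$. Since $\mathcal N_n$ and $\mathcal M_n$ involve only earlier terms, formula (5.2) defines all the terms recursively.

Apply Lemma 5 with $H=(\ell+1)/\sigma$, and fix an integer $\bar n\ge\max(1,s_0/\sigma)$. For $n>\bar n$, solving for the $n$-th term does not raise the degree in $\tau$. By induction there is $n_0$ such that $(U_n,\eta_n)$ has degree at most $n_0n$ in $\tau$, for every $n$.

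### Step 2: convergence

Let $\Pi_l$ be the projection onto spherical harmonics of degree $l$, applied to Cartesian components. For $f=\sum_i\tau^if_i(y,\omega)$ and $T\ge1$, define
$$
[f]_r=\sum_{i,l}T^i(1+l)^2\sup_{y\in\Omega_r}\|\Pi_lf_i(y,\cdot)\|_{L^2(\mathbb S^{d-1})}.
$$
We need three properties of this norm.

- We have $[f_1f_2]_r\le K[f_1]_r[f_2]_r$. Indeed, a product of harmonics of degrees $l\le l'$ has at most $2l+1$ components, all of degree at most $2l'$. Its $L^2$ norm is at most $K(1+l)^{1/2}$ times the product of the two $L^2$ norms.
- For a gradient field $\sum\psi_l\nabla Y_l$ with $\|Y_l\|_{L^2}=1$, an equivalent norm is obtained from the coefficients $\sqrt L\,\psi_l$. This is because the components of $\nabla Y_l$ involve only the degrees $l\pm1$.
- On terms of order $n$, the operator $\nabla$ has norm at most $Kn$, and $\partial_\tau$ has norm at most $n_0n/T$.

For $n>\bar n$, apply Lemma 5 with $s=n\sigma$ to each harmonic and each power of $\tau$. Treat $\partial_\tau U_n$ and $\partial_\tau\eta_n$ as part of the data, and sum. If $T$ is large, independently of $n$, these two terms are absorbed. We obtain
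$$
n[U_n]_r+n^2[\eta_n]_r\le K\big([\mathcal N_n]_r+n[\mathcal M_n]_r\big). \tag{6.3}
$$

Let $N_n(r)=[\Xi_n]_r+n[\hat\eta_n]_r$. Estimate (6.3) controls every part of $N_n(r)$ except $\partial_yU_n$.

Let $r'<r$. Where $|y|\le\xi_*/2$, the equation can be solved for $\partial_yU_n$. This gives the bound $K(n[U_n]_r+[\mathcal N_n]_r)$. On the rest of $\Omega_{r'}$, Cauchy's estimate gives the bound $K[U_n]_r/(r-r')$.

Now expand $\mathcal N$ and $\mathcal M$. For $\mathcal M$, use $n_1+\dots+n_i\le i\,n_1\cdots n_i$. We find
$$
N_n(r')\le\Big(1+\frac1{n(r-r')}\Big)\sum_{i\ge2}K^i\sum_{n_1+\dots+n_i=n}N_{n_1}(r)\cdots N_{n_i}(r).
$$
Put $A_n=\sup_r(1-r)^{n-1}N_n(r)$, and choose $r=r'+(1-r')/n$. Each product above is at most
$$(1-r)^{2-n}A_{n_1}\cdots A_{n_i}\le e\,(1-r')^{2-n}A_{n_1}\cdots A_{n_i},$$
and the prefactor is at most $2/(1-r')$. Thus
$$
A_n\le\sum_{i\ge2}K^i\sum_{n_1+\dots+n_i=n}A_{n_1}\cdots A_{n_i}\qquad(n>\bar n).
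$$
So $\sum A_n\zeta^n$ is majorized by the solution $\mathsf A(\zeta)$, with $\mathsf A(0)=0$, of
$$\mathsf A=\sum_{n\le\bar n}A_n\zeta^n+\frac{(K\mathsf A)^2}{1-K\mathsf A}.$$
By the implicit function theorem $\mathsf A$ is analytic at $0$. Hence $A_n\le K^n$.

For $\tau\le-T$ and $y\in\Omega_0$, the $n$-th term of the series for $\Xi$ is therefore bounded by $(K|\tau|^{n_0}e^{\sigma\tau})^n$. So (6.2) converges to a real solution of (6.1) for $0\le y<\xi_*e^{\epsilon_0}$ and $\tau\le\tau_0$, provided $\tau_0$ is sufficiently negative.

Each further derivative in $\tau$ or $\omega$ costs a factor $Kn$. Further $y$-derivatives are controlled by Cauchy's estimate away from $y=0$, and by the equation near the noncharacteristic boundary $y=0$. The solution is thus smooth up to the shock, and
$$
\text{every derivative of }(U,\eta)\text{, including order zero, is }O(|\tau|e^{\sigma\tau})\quad\text{as }\tau\to-\infty. \tag{6.4}
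$$
By (3.3) and (4.4), $\mathcal A=(2+o(1))e^{\sigma\tau}$. After decreasing $\tau_0$,
$$
e^{\sigma\tau}\le\mathcal A\le3e^{\sigma\tau}\qquad(\tau\le\tau_0). \tag{6.5}
$$

### Step 3: extension to all of space

Fix $\xi_1\in(\xi_*,\xi_*e^{\epsilon_0})$. If $\tau_0$ is sufficiently negative, the solution just constructed is defined near $\xi=\xi_1$. For $\xi\ge\xi_1$, use the coordinates
$$\vartheta=t/|x|^\lambda=-e^{-\lambda\xi},\qquad \varrho=-\log|x|=\tau-\xi,\qquad\omega,$$
and the unknowns $(\rho,|x|^\mu u,|x|^{2\mu}p)$. The Euler equations become a symmetrizable quasilinear system whose coefficients do not depend explicitly on $\varrho$.

In these variables Guderley's solution depends only on $\vartheta$. It is smooth on the closed interval $[-e^{-\lambda\xi_1},0]$, with positive density and pressure. To see this at $\vartheta=0$, note that near $(V,C)=(0,0)$ equations (2.1)–(2.2) form an analytic system with linearization $-\lambda\,\mathrm{Id}$. By Poincaré's linearization theorem, $V$ and $C$ are analytic in $\vartheta$. Moreover $C'/C+\lambda$ and $R'/R$ are analytic functions of $(V,C)$ that vanish at the origin. So $C/|\vartheta|$ and $R$ extend analytically, with positive limits.

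Relative to the symmetrizer, the coefficient of $\partial_\vartheta$ has eigenvalues $W$ and $W\pm C$. These are positive on the whole interval, because $\xi_1>\xi_*$. Near Guderley's solution the system is therefore symmetric hyperbolic, with $\vartheta$ as time.

The standard theory [13] now applies. Smooth compactly supported perturbations of the data at $\xi=\xi_1$, small in one fixed high Sobolev norm, give smooth solutions up to $\vartheta=0$. Each higher Sobolev norm of the perturbation is bounded by a constant times that of its data. The propagation speed in $\varrho$ is bounded.

Let $\tau_1\ll\tau_0$. As data take $U|_{\xi=\xi_1}$, multiplied by a cutoff in $\tau$ that is supported in $[\tau_1-2,\tau_0]$ and equals $1$ on $[\tau_1-1,\tau_0-1]$. By (6.4) these data are small, uniformly in $\tau_1$, once $\tau_0$ is fixed sufficiently negative.

Where the cutoff equals $1$, the inner and outer solutions agree on the noncharacteristic surface $\xi=\xi_1$, so they join smoothly. Together with the state $(1,0,0)$ ahead of the shock, they form a solution on all of $\mathbb R^d$ for $\tau_1\le\tau\le\tau_0-2$.

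By finite propagation speed, the perturbation vanishes for $|x|\ge Ke^{-\tau_1}$. At time $\tau_1$ the outer solution depends only on data with $\tau\le\tau_1+K$. Hence every $C^j$ norm of the perturbation at that time is $O(|\tau_1|e^{\sigma\tau_1})$ in similarity variables.

Finally, the shift $\tau\mapsto\tau-\tau_1$ is a scaling symmetry of the Euler equations that fixes Guderley's solution. It moves the initial time to $t=-1$. Set $\varepsilon=e^{\sigma\tau_1}$ and $\delta=e^{\sigma(\tau_0-2)}$. Items 1 and 2 of Theorem B follow from the previous paragraph, and item 3 follows from (6.5). ∎

## 7. Proof of Theorem C

**Lemma 6.** *Fix $L\ge0$ and $s>0$ with $s\ne1$. If $\gamma-1$ is small enough, then $E(s,L)$ has the sign of $s-1$.*

*Proof.* In this proof $\epsilon=W(0)=(\gamma-1)/(\gamma+1)\to0$. All estimates are uniform in $\gamma$ and in $\xi\in[0,\xi_*)$.

*The profile.* We have $\epsilon\le W\le C\le C(0)=\sqrt\epsilon\,(1+o(1))$. Lemma 1 gives
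$$\mu,k=O(\sqrt\epsilon),\qquad \tfrac43\le V'\le d,\qquad \xi_*=O(\sqrt\epsilon),\qquad 0\le\Theta\le K\sqrt\epsilon/W .$$
Integrating the last bound gives $\log(C/C_*)\le K\sqrt\epsilon\log(W_*/W)$. So both $C$ and $W_*=C_*$ equal $\sqrt\epsilon\,(1+o(1))$. By convexity,
$$\log\frac{W_*}W\le\frac{W_*-W}{W_*-\epsilon}\log\frac{W_*}\epsilon .$$
Therefore $C-C_*=o(W_*-W)$, that is, $C-W=(V_*-V)(1+o(1))$.

The other root of $g$ is $k/(mV_*)=o(1)$, and $V=-1+o(1)$. Hence
$$
(C+W)q=\frac g{C-W}=m+o(1),\qquad \alpha=\lambda-(d-2)V-k-dC-(C+W)q=o(1).
$$
At $\xi=0$ this gives $Cq\to m$ and $V'\to d$. By (3.5), $z(0)\to s-1$, while $z_+(0)$, $\psi(0)$ and $C\kappa(0)$ stay bounded.

*The regular components.* Let $M(\xi)=1+\sup_{[0,\xi]}(|z|+|z_+|)$ and $c=\min(s/d,1/2)$. Integrate the last two equations of (3.4), using $W$ as the independent variable. Since $s+\lambda+2V\ge-1$ and $\frac43\le V'\le d$, we obtain
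$$
C|\kappa|\le KM(\epsilon/W)^c,\qquad C|\psi|\le KM\sqrt\epsilon\,(W/\epsilon)^{3/4}\le KM\epsilon^{1/8}.
$$
The equation for $z_+$ then gives $|z_+'|\le KM/\sqrt\epsilon$. Since $\xi_*=O(\sqrt\epsilon)$, Gronwall's inequality yields $M\le K(1+\sup_{[0,\xi]}|z|)$.

*The component $z$.* Insert these bounds and $C\Theta\le K\epsilon/W$ into (3.6):
$$
|(C-W)z'-sz|\le\big(o(1)+K(\epsilon/W)^c\big)\Big(1+\sup_{[0,\xi]}|z|\Big).
$$
The initial interval where $W\le\epsilon^{3/4}$ has length $O(\epsilon^{3/4})$, and $C-W\ge\sqrt\epsilon/2$ on it. So $z=s-1+o(1)$ there.

Beyond this interval, the first factor on the right is $o(1)$. A continuity argument then shows that $z$ keeps its sign and satisfies $(C-W)|z|'\ge s|z|/2$. Thus $z$ diverges at $\xi_*$ with the sign of $s-1$. Lemma 2 finishes the proof. ∎

*Proof of Theorem C.* For $\gamma$ near $1$, Lemma 6 gives
$$E(\delta',L)<0,\qquad E(1-\delta',L)<0,\qquad E(1+\delta',L)>0 .$$
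By Proposition 4, $E(s,L)>0$ for small $s>0$. So $E(\cdot,L)$ has a zero in $(0,\delta')$ and a zero in $(1-\delta',1+\delta')$. Section 6 applies to the first of these. ∎
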